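\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbf R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\PDO}{$\Psi$DO}
\renewcommand{\d}{\mathrm d}

\title{The light ray transform in the presence of conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the weighted light ray transform $L$ on a Lorentzian manifold of dimension $1+n$. We prove that for $n\ge3$ and a generic metric, a filtered back-projection recovers all spacelike singularities of $f$ from $Lf$, with no assumption on conjugate points. For an arbitrary metric, we show that the artifacts caused by conjugate points are of lower order if and only if a Poisson bracket condition holds, and that a weaker condition already rules out cancellation of singularities.
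\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth Lorentzian manifold, $\dim M=1+n\ge3$. Our subject is the weighted light ray transform
\[
L_\kappa f(\gamma)=\int\kappa(\gamma,s)f(\gamma(s))\,\d s,
\]
where $\gamma$ runs over an open set of null geodesics, possibly a very small one. High frequency boundary measurements for the wave equation determine this transform of a time dependent potential \cite{SY}. We ask which singularities of $f$ can be read from $L_\kappa f$ when the geodesics have conjugate points.

Timelike singularities leave no trace in $L_\kappa f$, and lightlike ones can be lost as well \cite{Wang}. Lassas, Oksanen, Stefanov and Uhlmann \cite[Theorem~3.1]{LOSU} recovered the spacelike ones along a null geodesic \emph{without conjugate points}. Given a spacelike covector conormal to it, they found a pseudodifferential operator (\PDO) $\chi$ such that $L_\kappa^*\chi L_\kappa$ is a \PDO\ of order $-1$, elliptic at that covector. They also showed that singularities at conjugate points can cancel if $n=2$, as on Riemannian surfaces \cite{MSU}.

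For $n\ge3$, the results on conjugate points that we know are of two kinds. One may avoid them by assuming the Bolker condition at a single point of the canonical relation; see \cite[Section~9]{SU12} and, in the analytic category, \cite{MST}. Or one may impose some structure on them and compute the Fourier integral operator (FIO) that they add to the normal operator. In the Riemannian case, Stefanov and Uhlmann \cite{SU12} did this for folds, and Holman and Uhlmann \cite{HU} for regular conjugate points. Wang \cite{Wang} considered static spacetimes, and Chihara \cite{Ch} double fibrations. To recover singularities, \cite{SU12,HU} also assume that this FIO is associated with a local canonical graph. Even the regularity assumption is not generic \cite[Remark~3]{HU}. We refer to \cite{JR} for a recent survey.

We prove that \emph{for $n\ge3$ and a residual set of metrics, the theorem of \cite{LOSU} holds with no hypothesis on conjugate points} (Theorem~\ref{thm_generic}). Conjugate points survive perturbations of $g$, so these metrics do have them in general, and we restrict neither their number nor their multiplicity or type. One residual set serves for all geodesics, covectors and weights. For these metrics, spacelike singularities never cancel: if $\kappa$ has no zeros, then
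\begin{equation}\label{WF}
\WF^{s+1/2}(L_\kappa f)\setminus\mathcal L=C\circ\WF^s(f),\qquad s\in\R\cup\{\infty\}.
\end{equation}
Here $\WF^s$ is the $H^s$ wave front set, $C$ is the spacelike part of the canonical relation, and $\mathcal L$ is the line bundle to which its lightlike part projects.

Two further results apply to every metric. Theorem~\ref{thm_iff} says that $L^*_\kappa\chi L_\kappa$ is a \PDO\ modulo an operator of lower order, for all filters $\chi$, \emph{if and only if} the conjugate points satisfy a Poisson bracket condition. Theorem~\ref{thm_WF} gives \eqref{WF} under a weaker condition. Some condition is needed, since \eqref{WF} fails in the Schwarzschild spacetime, and on an open set of metrics when $n=2$. We do not claim a converse to Theorem~\ref{thm_WF}: when its hypothesis fails, the answer can depend on $\kappa$.

Our bracket condition is a phase space analog of the curvature condition of Christ, Nagel, Stein and Wainger \cite{CNSW}. From them we borrow the use of high powers of an operator and of submanifolds invariant to infinite order. The perturbations of the metric are of the kind introduced by Klingenberg and Takens \cite{KT}.

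Section~\ref{sec_model} treats a model problem, the average of a family of FIOs. In section~\ref{sec_L} we reduce the light ray transform to that model, and section~\ref{sec_gen} deals with generic metrics. Examples of cancellation are in section~\ref{sec_ex}. Section~\ref{sec_app} contains two applications, one of them to generic injectivity.

\section{The model case}\label{sec_model}

Operators are classical unless another symbol class is specified. We write $\|\cdot\|_s$ for the $H^s$ norm, $\equiv$ for equality modulo smoothing operators, $\alpha=\xi\cdot\d x$ for the canonical one-form, $H_u=u_\xi\cdot\p_x-u_x\cdot\p_\xi$, and $\{u,v\}=H_uv$. For the calculus of \PDO s and FIOs we refer to \cite{H}.

\subsection{Families of FIOs}
Let $\Phi_\theta$, with $\theta$ near $0\in\R^m$, be a smooth family of homogeneous canonical transformations defined near $p_0\in T^*\R^d\setminus0$. Each of them preserves $\alpha$. Thus $\Phi(\theta,p)=\Phi_\theta(p)$ satisfies
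\begin{equation}\label{ham}
\Phi^*\alpha=\alpha-\sum q_j(\theta,p)\,\d\theta_j
\end{equation}
with real $q_j$, homogeneous of degree one. We call $q=(q_1,\dots,q_m)$ the \emph{Hamiltonians} of the family. The inverse family has Hamiltonians $-q(\theta,\Phi_\theta^{-1}p)$. Set
\[
X_j=\p_{\theta_j},\qquad X_j'=\p_{\theta_j}+H_{q_j}.
\]
The exterior derivative of \eqref{ham} shows that $X_j'$ is the lift of $\p_{\theta_j}$ tangent to the level sets of $\Phi$. Let $\mathfrak h$ be the real span of the functions
\begin{equation}\label{word}
Z_1\cdots Z_kq_l,\qquad k\ge0,\quad Z_i\in\{X_1,\dots,X_m,X_1',\dots,X_m'\}.
\end{equation}
We say that $\Phi$ is of \emph{finite type} at $p_0$ if some element of $\mathfrak h$ does not vanish at $(0,p_0)$.

An \emph{FIO family} consists of FIOs $U_\theta$ of order zero associated with $\Phi_\theta$, with phases and amplitudes smooth in $\theta$. We require the kernel to be compactly supported, also in $\theta$, and the essential support, viewed as a set of points $(\theta,p)$, to be conically compact. By \eqref{ham}, the $\theta_j$ derivative of the phase equals $q_j$ on the critical set. Hence
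\begin{equation}\label{DU}
D_{\theta_j}U_\theta=U_\theta\Op(q_j(\theta,\cdot))+V_{j,\theta},
\end{equation}
where $q_j$ is cut off outside a neighborhood of the essential support, and $V_{j,\theta}$ is bounded on every $H^s$, uniformly in $\theta$. We will determine when $R=\int U_\theta\,\d\theta$ gains derivatives.

\subsection{The finite type case}

\begin{lemma}\label{lem_vdc}
Let $k\ge1$. Assume that at each point of the essential support of $U_\theta$ we have $\p_\theta^\beta q\ne0$ for some $|\beta|\le k$. Then $R:H^s\to H^{s+\delta}$ for all $s$, with $\delta=1/(4k+1)$.
\end{lemma}

\begin{proof}
Choose a zeroth order symbol $b(\theta,x,\xi)$ with $U_\theta\Op(b)\equiv U_\theta$, supported in $|\xi|\ge1$ and in a conically compact set on which the assumption holds. Near each point of that set, some $q_j$ has a nonvanishing derivative of order at most $k$ in a fixed $\theta$ direction. The one-dimensional sublevel set estimate and Fubini's theorem give
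\begin{equation}\label{sub}
\big|\{\theta:\ (\theta,x,\xi)\in\supp b,\ |q|\le\eps|\xi|\}\big|\le C\eps^{1/k}.
\end{equation}

Put $\rho=2k\delta$, so that $2\rho-1=-\delta$. Take $\psi\in C_0^\infty(\R^m)$ equal to $1$ near $0$, let $\psi_j(t)=(1-\psi(t))t_j/|t|^2$, and set
\[
a_0=b\,\psi(|\xi|^{\rho-1}q),\qquad a_j=b\,|\xi|^{\rho-1}\psi_j(|\xi|^{\rho-1}q),\quad 1\le j\le m.
\]
Then $b=a_0+\sum q_ja_j$. In the class $S_{1-\rho,\rho}$, the symbols $a_0$, $a_j$ and $\p_{\theta,x}a_j$ have orders $0$, $\rho-1$ and $-\delta$, respectively. Since $q_j$ is classical, $\Op(q_ja_j)-\Op(q_j)\Op(a_j)$ has order $-\delta$. We use \eqref{DU} and integrate by parts in $\theta$. Modulo operators mapping $H^s$ to $H^{s+\delta}$, this gives
\[
R=\int U_\theta\Op(a_0)\,\d\theta-\sum_{j}\int U_\theta\Op(D_{\theta_j}a_j)\,\d\theta .
\]
The sum also maps $H^s$ to $H^{s+\delta}$. All derivatives of $a_0$ are supported where $|q|\le C|\xi|^{1-\rho}$. By \eqref{sub}, $a_0$ is therefore a symbol of type $(1-\rho,\rho)$ and order $-\rho/(2k)=-\delta$ with values in the Hilbert space $L^2(\d\theta)$. As $\rho<1/2$, we obtain
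\[
\Big\|\int U_\theta\Op(a_0)f\,\d\theta\Big\|_{s+\delta}^2\le C\int\|\Op(a_0)f\|_{s+\delta}^2\,\d\theta\le C'\|f\|_s^2.\qedhere
\]
\end{proof}

\begin{proposition}\label{pr_fin}
Let $\Phi$ be of finite type at $p_0$. Then there are $\delta>0$ and a conic neighborhood of $(0,p_0)$ such that $R:H^s\to H^{s+\delta}$ for all $s$ and all FIO families essentially supported in it.
\end{proposition}

\begin{proof}
Choose a function \eqref{word} that does not vanish at $(0,p_0)$. By Lemma~\ref{lem_vdc} we may assume $k\ge1$. The operator $(R^*R)^k$ is the integral of the FIO family
$U_{\theta^{2k}}^*U_{\theta^{2k-1}}\cdots U_{\theta^2}^*U_{\theta^1}$, where $\theta^i\in\R^m$. Put $\theta^0=0$, $t^i=\theta^i-\theta^{i-1}$, $w_0=(0,p)$, and
\[
w_i=\exp(t^i\cdot X)w_{i-1}\ \text{ for odd }i,\qquad w_i=\exp(t^i\cdot X')w_{i-1}\ \text{ for even }i.
\]
Thus $w_1=(\theta^1,p)$, $w_2=(\theta^2,\Phi_{\theta^2}^{-1}\Phi_{\theta^1}p)$, and so on. The Hamiltonians of the composed family corresponding to $\theta^{2k}$ are $-q(w_{2k})$. For each $i\le k$, differentiate $q_l(w_{2k})$ in the component of $(t^{2i-1},t^{2i})$ that multiplies $Z_i$. At $t=0$, $p=p_0$, the result is $Z_1\cdots Z_kq_l(0,p_0)\ne0$.

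If the essential support is small enough, Lemma~\ref{lem_vdc} therefore applies to $(R^*R)^k$. It gives $(R^*R)^k\le C\langle D\rangle^{-\delta_0}$ on $L^2$, where $\delta_0=1/(4k+1)$. The $k$-th root is operator monotone (the L\"owner--Heinz inequality), so $R^*R\le C'\langle D\rangle^{-\delta_0/k}$. Thus $R:H^{-\delta}\to L^2$ with $\delta=\delta_0/(2k)$. For the other Sobolev indices, apply this to $\langle D\rangle^sU_\theta\langle D\rangle^{-s}$, which is a family of the same kind modulo smoothing operators.
\end{proof}

\subsection{The infinite type case}

\begin{lemma}\label{lem_quasi}
Let $\mathfrak g$ be a Lie algebra, under the Poisson bracket, of real functions near $p_0$ which are homogeneous of degree one and vanish at $p_0$. Let $0<\eps<1/2$. Then there are $w_\lambda$, $\lambda\gg1$, with $\|w_\lambda\|_0=1$ and $\|w_\lambda\|_s\le C_s\lambda^s$ for all $s$, such that
\begin{itemize}
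\item[(a)] $\|Bw_\lambda\|_0\to0$ if $B$ is a \PDO\ of order zero whose principal symbol vanishes at $p_0$;
\item[(b)] $\|Aw_\lambda\|_0\le C_A\lambda^\eps$ if $A$ is a \PDO\ of order one whose principal symbol agrees near $p_0$ with an element of $\mathfrak g$.
\end{itemize}
\end{lemma}

\begin{proof}
The fields $H_h$, $h\in\mathfrak g$, commute with the radial field $V_0=\xi\cdot\p_\xi$, and together with it they span a Lie algebra $\mathfrak v$. Choose $V_1,\dots,V_e\in\mathfrak v$ so that the values of $V_0,\dots,V_e$ at $p_0$ form a basis of $\mathfrak v(p_0)$. Let $O$ be the conic submanifold parameterized by $\exp(t_eV_e)\cdots\exp(t_0V_0)p_0$. Let $\mathcal I$ be the set of functions whose restriction to $O$ is flat at $p_0$.

We have $u\in\mathcal I$ exactly when $V_0^{a_0}\cdots V_e^{a_e}u(p_0)=0$ for all $a$. Every element of $\mathfrak v$ is a combination of the $V_i$ and of an element vanishing at $p_0$, and reordering a product changes it by shorter products. By induction on the length, $u\in\mathcal I$ exactly when $Wu(p_0)=0$ for every product $W$ of elements of $\mathfrak v$, the empty one included. It follows that
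\begin{equation}\label{ideal}
\mathfrak g\subset\mathcal I,\qquad\mathfrak v\,\mathcal I\subset\mathcal I.
\end{equation}
In particular, the $V_i$ form a frame of $TO$ up to errors flat at $p_0$. Since $\alpha(V_0)=0$ and $\alpha(H_h)=h$, the pullback of $\alpha$ to $O$ is flat at $p_0$. Hence $T_{p_0}O$ is isotropic.

Next we put $O$ in a normal form. By Egorov's theorem we may conjugate by $e^{i\tau\langle D\rangle}$, that is, apply the map $(x,\xi)\mapsto(x+\tau\xi/|\xi|,\xi)$. Let $|\xi|=1$ at $p_0$. A vector $(\dot x,\dot\xi)\in T_{p_0}O$ with $\dot\xi\perp\xi$ becomes vertical exactly when $\dot x=-\tau\dot\xi$. By isotropy, vectors $\dot\xi$ that arise in this way for different $\tau$ are orthogonal. So for all but finitely many $\tau$, only radial vectors become vertical. We may therefore assume that $O=\{(x,\lambda\nu(x)):x\in Y,\ \lambda>0\}$, where $Y$ is a submanifold and $\nu$ is a covector field along $Y$. As $\nu|_{TY}$ is flat, a flat change makes $\nu$ conormal to $Y$, and this does not affect $\mathcal I$. In suitable coordinates $x=(x_1,x',x'')$ we then have $p_0=(0,\d x_1)$ and
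\[
O=\{x_1=0,\ x''=0,\ \xi'=0,\ \xi''=0,\ \xi_1>0\}.
\]

For $h\in\mathfrak g$, the functions $h$, $\p_{\xi''}h=H_hx''$ and $\p_{x''}h=-H_h\xi''$ lie in $\mathcal I$ by \eqref{ideal}. Fix an integer $N\ge1/\eps$. By Taylor's formula, $h$ is a combination, with smooth coefficients homogeneous of degree zero, of
\begin{equation}\label{mon}
x_1\xi_1,\quad\xi_i',\quad x_i''x_j''\xi_1,\quad x_i''\xi_j'',\quad\xi_i''\xi_j''/\xi_1,\quad (x')^\beta\xi_1\ \ (|\beta|=N).
\end{equation}
Take $v\ne0$ with $\hat v\in C_0^\infty(\{\xi_1>0\})$, and let $w_\lambda$ be $v(\lambda x_1,\lambda^\eps x',\lambda^{1/2}x'')$, cut off to the coordinate patch and normalized. It has frequency of size $\lambda$ and is $O(\lambda^{-\infty})$ outside every conic neighborhood of $p_0$. This gives the Sobolev bounds and (a). By scaling, each operator with a symbol in \eqref{mon} maps $w_\lambda$ to $O(\lambda^\eps)$ in $L^2$, which gives (b).
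\end{proof}

\begin{proposition}\label{pr_inf}
Assume that $\Phi$ is not of finite type at $p_0$ and that $U_0$ is elliptic at $p_0$. Then there is $\psi\in C^\infty(\R^m)$ such that $R_\psi=\int\psi(\theta)U_\theta\,\d\theta$ is not bounded from $H^{-\delta}$ to $L^2$ for any $\delta>0$.
\end{proposition}

\begin{proof}
Otherwise Baire's theorem in $C^\infty(\R^m)$ gives $\delta>0$, $l$ and $C$ with
\begin{equation}\label{baire}
\|R_\psi f\|_0\le C\|\psi\|_{C^l}\|f\|_{-\delta}\quad\text{for all }\psi,f.
\end{equation}
The space $\mathfrak h$ is stable under $X_j$ and $H_{q_j}=X_j'-X_j$, hence under the iterated commutators $H_{\p_\theta^\beta q_j}$. So the Lie algebra $\mathfrak g$ generated by the functions $\p_\theta^\beta q_j(0,\cdot)$ vanishes at $p_0$. Take $w_\lambda$ from Lemma~\ref{lem_quasi}. Expanding $q$ in $\theta$ to a large order $N$, we get from \eqref{DU}
\[
\|\p_\theta U_\theta w_\lambda\|_0\le C\lambda^\eps+C|\theta|^N\lambda\le C'\lambda^\eps\quad\text{for }|\theta|\le\lambda^{-2\eps}.
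\]
For those $\theta$ we thus have $\|U_\theta w_\lambda-U_0w_\lambda\|_0\le C\lambda^{-\eps}$. On the other hand, $\|U_0w_\lambda\|_0^2$ tends to the principal symbol of $U_0^*U_0$ at $p_0$, which is positive. Let $\psi\ge0$ be a bump function of integral one rescaled to the ball $|\theta|\le\lambda^{-2\eps}$. Then \eqref{baire} gives $0<c\le C\lambda^{2\eps(m+l)-\delta}$ for all large $\lambda$, which is false for small $\eps$.
\end{proof}

\section{The Lorentzian case}\label{sec_L}

From now on $m=n-2$. A \emph{family of rays} is a manifold $\M$ of dimension $2n-1$ together with null geodesics $\gamma_z:[0,\ell]\to M$ depending smoothly on $z\in\M$, such that $(z,s)\mapsto\R\dot\gamma_z(s)$ is a local diffeomorphism into the bundle of null lines. We assume that each $\gamma_z$ is injective. This holds in every causal spacetime, and it is implicit in \cite{LOSU}, where the point-geodesic relation is taken to be embedded. Let $\Omega\subset M$ be open, with the endpoints of all $\gamma_z$ outside $\overline\Omega$. For $\kappa\in C^\infty(\M\times[0,\ell])$ we write
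\[
Lf(z)=L_\kappa f(z)=\int_0^\ell\kappa(z,s)f(\gamma_z(s))\,\d s,\qquad f\in\mathcal E'(\Omega).
\]
Adjoints are taken with respect to fixed smooth positive densities.

\subsection{Point-geodesic relation}
We use the following facts from \cite[Section~3.1, Lemmas~3.1, 3.4, 3.8]{LOSU}; none of them requires absence of conjugate points. The kernel of $L$ is conormal to the submanifold $\{(z,\gamma_z(s))\}$, of codimension $n$, and its symbol is a nonvanishing multiple of $\kappa$. The canonical relation is parameterized by the triples $c=(z,s,\xi)$ with $0<s<\ell$, $0\ne\xi\in T^*_{\gamma_z(s)}M$ and $\xi(\dot\gamma_z(s))=0$. Its projections are
\[
\pi_\M(c)=\xi\circ\p_z\gamma_z(s)\in T_z^*\M\setminus0,\qquad\pi_M(c)=(\gamma_z(s),\xi),
\]
and $\pi_\M^*\alpha=\pi_M^*\alpha$. The covector $\xi$ is spacelike or lightlike, and it is lightlike exactly when $\pi_\M(c)$ belongs to a certain line subbundle $\mathcal L\subset T^*\M$. Let $C$ be the $3n$-dimensional manifold of triples with spacelike $\xi$. On $C$, the map $\pi_\M$ is an immersion and $\pi_M$ is a submersion. Finally, the variation fields $I_w=\p_z\gamma_z\cdot w$, $w\in T_z\M$, together with $\dot\gamma_z$ and $s\dot\gamma_z$, span the Jacobi fields $I$ with $I'\perp\dot\gamma_z$.

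The fiber $\pi_M^{-1}(x,\xi)\subset C$ has dimension $m$. It is locally parameterized by the null directions at $x$ annihilated by $\xi$, and its projection to $\M$ is an immersion. By a \emph{filter} we mean a \PDO\ $\chi$ of order zero on $\M$, with compactly supported kernel and with essential support disjoint from $\mathcal L$.

\subsection{Conjugate pairs}
The Wronskian $\omega(J,I)=g(J',I)-g(J,I')$ is a symplectic form on the Jacobi fields along $\gamma_z$. By the last fact above, each $\zeta\in T_z^*\M$ has the form $w\mapsto\omega(J_\zeta,I_w)$, where the Jacobi field $J_\zeta\perp\dot\gamma_z$ is unique up to adding a constant multiple of $\dot\gamma_z$. For $\zeta=\pi_\M(z,s,\xi)$ we can take
\begin{equation}\label{Jz}
J_\zeta(s)=0,\qquad J_\zeta'(s)=\xi^\sharp.
\end{equation}
Let $[J_\zeta]$ be the class of $J_\zeta$ in $\dot\gamma_z^\perp/\R\dot\gamma_z$. For $\zeta\notin\mathcal L$ it is a nontrivial solution of a linear second order equation, and its zeros in $(0,\ell)$ correspond bijectively to the preimages of $\zeta$ in $C$; compare \cite[Lemma~3.6]{LOSU}. In particular, there are finitely many preimages, and they lie over distinct, mutually conjugate points of $\gamma_z$.

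We call distinct $c,c'\in C$ with the same image $\zeta$ a \emph{conjugate pair}. The images of small conic neighborhoods of $c$ and $c'$ are two submanifolds $\Gamma,\Gamma'$ of codimension $m$ through $\zeta$. Since $\pi_\M^*\d\alpha=\pi_M^*\d\alpha$, they are coisotropic, and their characteristic leaves are the images of the fibers of $\pi_M$.

\begin{definition}
The pair is of \emph{finite type} if some iterated Poisson bracket of defining functions of $\Gamma$ and $\Gamma'$ does not vanish at $\zeta$. It is \emph{stigmatic} if there is a submanifold $O\subset\Gamma\cap\Gamma'$ through $\zeta$ such that, at each point of $O$, the tangent spaces of both characteristic leaves are contained in $TO$.
\end{definition}

The first notion does not depend on the defining functions, because the ideal generated by them and their iterated brackets is closed under brackets, by the Leibniz rule. For a stigmatic pair, the Hamilton fields of the defining functions are tangent to $O$, so all brackets vanish on $O$. Hence \emph{pairs of finite type are not stigmatic}. When $n=2$ the leaves are points, and every conjugate pair is stigmatic.

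\subsection{$L_\kappa$ as a family of FIOs}\label{sec_slice}
Fix a closed set $K\subset\overline\Omega$ and $\zeta_0\in T_{z_0}^*\M\setminus\mathcal L$. Let $c_1,\dots,c_N$ be the preimages of $\zeta_0$ over $K$, let $p_i=\pi_M(c_i)$, and let $\Gamma_i$ be the image of a small conic neighborhood of $c_i$. By compactness and homogeneity, for $\zeta$ close to $\zeta_0$, all preimages of $\zeta$ over $K$ are close to the $c_i$.

Choose coordinates $z=(\theta,y)\in\R^m\times\R^{1+n}$ centered at $z_0$ so that $\d\theta$ is bijective on the tangent space at $c_i$ of the fiber $\pi_M^{-1}(p_i)$, for every $i$. A generic linear change of any chart achieves this. Let $(\hat\theta,\eta)$ be the dual variables. Near $c_i$, the functions $\theta$ and $p=(x,\xi)$ are coordinates on $C$, and
\begin{equation}\label{forms}
\hat\theta\cdot\d\theta+\eta\cdot\d y=\xi\cdot\d x .
\end{equation}
For fixed $\theta$, the map $\Phi_\theta^i:p\mapsto(y,\eta)$ is therefore a homogeneous canonical transformation. Consequently $\Gamma_i=\{\hat\theta=\sigma^i(\theta,y,\eta)\}$ for some smooth $\sigma^i$. By \eqref{forms}, the family $\Phi^{ji}_\theta=(\Phi_\theta^j)^{-1}\Phi_\theta^i$ has the Hamiltonians
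\begin{equation}\label{qji}
q^{ji}(\theta,p)=(\sigma^i-\sigma^j)(\theta,\Phi_\theta^ip).
\end{equation}

\begin{lemma}\label{lem_type}
The pair $(c_i,c_j)$, $i\ne j$, is of finite type if and only if $\Phi^{ji}$ is of finite type at $p_i$.
\end{lemma}

\begin{proof}
Take the defining functions $P_l^i=\hat\theta_l-\sigma_l^i$. On functions of $(\theta,y,\eta)$, the bracket with $P_l^i$ acts as $\p_{\theta_l}-H_{\sigma_l^i}$. Since $(\Phi_\theta^i)^{-1}$ has the Hamiltonians $-\sigma^i$, this is the lift of $\p_{\theta_l}$ tangent to the level sets of $(\Phi_\theta^i)^{-1}(y,\eta)$. In the variables $\theta$ and $p=(\Phi_\theta^i)^{-1}(y,\eta)$, the brackets with $P_l^i$ and $P_l^j$ are therefore the fields $X_l$ and $X_l'$ of $\Phi^{ji}$. The function $\{P_l^i,P_k^i\}$ is independent of $\hat\theta$ and vanishes on $\Gamma_i$, so it is zero. Moreover $P_l^j-P_l^i=q_l^{ji}$. Hence the Lie algebra generated by all $P_l^i$ and $P_l^j$ is spanned by the $P_l^i$ and $\mathfrak h$.
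\end{proof}

Assume now that the $c_i$ lie over $\Omega$. Let $B_i$ be zeroth order \PDO s, microlocally equal to the identity near $p_i$, with small supports and essential supports. If a filter $\chi$ is essentially supported close enough to $\R_+\zeta_0$, then
\begin{equation}\label{split}
\chi L\equiv\sum_i\chi LB_i,\qquad L^*\chi L\equiv\sum_{i,j}\N_{ji},\qquad\N_{ji}=(LB_j)^*\chi LB_i,
\end{equation}
where the kernels of the errors are smooth when the variables in $\Omega$ are near $K\cap\Omega$.

\begin{lemma}\label{lem_N}
(a) Let $A$ be a \PDO\ of order $\nu$ with kernel supported near $(z_0,z_0)$. Then $(LB_i)^*ALB_i$ is a \PDO\ of order $\nu-1$. Near $p_i$, its principal symbol is
\begin{equation}\label{symb}
\int_{\pi_M^{-1}(p)}|\kappa|^2\,\sigma[A]\circ\pi_\M\ \d\mu_p,
\end{equation}
where $\sigma[A]$ is the principal symbol of $A$ and $\mu_p$ is a smooth positive density.

(b) For $i\ne j$ we have $\langle D\rangle\N_{ji}\equiv\int U_\theta\,\d\theta$ in local coordinates, with an FIO family $U_\theta$ associated with $\Phi^{ji}$. Its essential support shrinks to the ray through $(0,p_i)$ as that of $\chi$ shrinks to $\R_+\zeta_0$. Replacing $\chi$ by $\psi(\theta)\chi$ multiplies $U_\theta$ by $\psi(\theta)$. If $\kappa$ has no zeros and $\chi$ is elliptic at $\zeta_0$, then $U_0$ is elliptic at $p_i$.
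\end{lemma}

\begin{proof}
Near $z_0$ and the base point of $p_i$, the point-geodesic relation is given by $h(z,x)=0$, where $h$ has values in $\R^n$ and $\d_xh$ has rank $n$. Composition with \PDO s preserves conormality. So the kernel of $ALB_i$ is, modulo a smooth function,
\[
\int_{\R^n}e^{i\tau\cdot h(\theta,y,x)}a(\theta,y,x,\tau)\,\d\tau .
\]
Here $a$ has order $\nu$ and is supported in a small cone around the point corresponding to $c_i$. On $h=0$, its leading part is a nonvanishing multiple of $\kappa\,\sigma[A]\,\sigma[B_i]$. For fixed $\theta$, this is the kernel of an FIO $T_\theta^i$ of order $\nu+n/2-(2n+2)/4=\nu-1/2$ associated with $\Phi_\theta^i$. In the same way, $LB_j$ is given near $z_0$ by FIOs $S_\theta^j$ of order $-1/2$. Then
\[
(LB_j)^*ALB_i\equiv\int(S_\theta^j)^*T_\theta^i\,\d\theta,
\]
and all claims follow from the calculus of FIOs associated with canonical graphs.
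\end{proof}

By (a), applied with $\nu=2s+1$, the operator $LB_i$ maps $H^s$ to $H^{s+1/2}$ near $z_0$, and by duality its adjoint gains half a derivative as well. If $\kappa$ has no zeros, it follows that near $\zeta_0$
\begin{equation}\label{one}
\WF^{s+1/2}(LB_if)=C\circ\WF^s(B_if),\qquad s\in\R\cup\{\infty\}.
\end{equation}
Indeed, both sides lie in $\Gamma_i$. Let $\zeta\in\Gamma_i$ correspond to $p$, let $u=B_if$, and let $B$ be a cutoff like $B_i$ at $p$. Then $L(1-B)u$ is smooth at $\zeta$. If $u\in H^s$ at $p$, we can arrange that $Bu\in H^s$, so $Lu\in H^{s+1/2}$ at $\zeta$. Conversely, let $Lu\in H^{s+1/2}$ at $\zeta$. Take $\chi$ elliptic at $\zeta$ with $\sigma[\chi]\ge0$ and $\chi LBu\in H^{s+1/2}$. Then $(LB)^*\chi LBu\in H^{s+1}$, and $(LB)^*\chi LB$ is elliptic at $p$ by \eqref{symb}.

\subsection{Conclusions}

\begin{theorem}\label{thm_WF}
Assume that $\kappa$ has no zeros and that no conjugate pair over $\Omega$ is stigmatic. Then \eqref{WF} holds for every $f\in\mathcal E'(\Omega)$.
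\end{theorem}

\begin{proof}
Take $\zeta_0\notin\mathcal L$ and $K=\supp f$, and let $W_i\subset\Gamma_i$ be the set \eqref{one}. Near $\zeta_0$, it is closed and is a union of characteristic leaves of $\Gamma_i$. By \eqref{split}, $\WF^{s+1/2}(Lf)\subset\bigcup W_i$ near $\zeta_0$. This is one inclusion.

For the other, suppose that $\zeta_0\in\bigcup W_i$ while $Lf\in H^{s+1/2}$ in a small neighborhood $\mathcal V$ of $\zeta_0$. Then no point of $\mathcal V$ belongs to exactly one $W_i$. Choose $\zeta\in\mathcal V\cap\bigcup W_i$ belonging to as few of the $W_i$ as possible, and let $W_1$, $W_2$ be two of those. The sets that miss $\zeta$ miss a neighborhood of it. By minimality, the remaining ones coincide in that neighborhood. There $W_1=W_2$ lies in $\Gamma_1\cap\Gamma_2$ and is invariant under the local Hamilton flows of the defining functions of both $\Gamma_1$ and $\Gamma_2$. By Sussmann's theorem \cite{Su}, an orbit of a collection of smooth vector fields is an immersed submanifold to which they are tangent. The orbit of $\zeta$ thus exhibits a stigmatic pair over $\Omega$, a contradiction.
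\end{proof}

\begin{theorem}\label{thm_iff}
Assume that $\kappa$ has no zeros. The following are equivalent.
\begin{itemize}
\item[(i)] Every conjugate pair over $\Omega$ is of finite type.
\item[(ii)] For every filter $\chi$ and every $\varphi\in C_0^\infty(\Omega)$ there is $\delta>0$ such that
\[
\varphi L_\kappa^*\chi L_\kappa\varphi=P+R,
\]
where $P$ is a \PDO\ of order $-1$ and $R:H^s\to H^{s+1+\delta}$ for all $s$.
\end{itemize}
In that case $P$ can be taken with essential support in the spacelike cone, and its principal symbol is $\varphi^2$ times \eqref{symb} with $A=\chi$.
\end{theorem}

\begin{proof}
Assume (i) and let $K=\supp\varphi$. By a finite microlocal partition of unity, we may take $\chi$ essentially supported in a sufficiently small conic neighborhood of some $\zeta_0$. In \eqref{split}, the terms $\N_{ii}$ give $P$ by Lemma~\ref{lem_N}(a). The other terms gain $1+\delta$ derivatives by Lemma~\ref{lem_type}, Lemma~\ref{lem_N}(b) and Proposition~\ref{pr_fin}.

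Assume (ii), and let $(c_1,c_2)$ be a conjugate pair over $\Omega$ with image $\zeta_0$. Take $\varphi=1$ near the supports of $B_1$ and $B_2$, and $\chi$ elliptic at $\zeta_0$ with small essential support. For every smooth $\psi(\theta)$, apply (ii) to the filter $\psi\chi$. Since $B_2^*PB_1\equiv0$, Lemma~\ref{lem_N}(b) shows that $\int\psi U_\theta\,\d\theta$ maps $H^{-\delta}$ to $L^2$ for some $\delta>0$. By Proposition~\ref{pr_inf} and Lemma~\ref{lem_type}, the pair is of finite type.
\end{proof}

\section{Generic metrics}\label{sec_gen}

In this section $n\ge3$. The space of smooth Lorentzian metrics on $M$ carries the Whitney $C^\infty$ topology, in which it is a Baire space.

\subsection{Refocusing Jacobi fields}
Consider triples $(x,\xi,v)$, where $\xi\in T_xM$ is a unit spacelike vector and $v\ne0$ is a null vector orthogonal to $\xi$. We parameterize them locally by $(b,r,\theta)$. Here $b\in\R^{2n+1}$ describes $(x,\xi)$, $\theta\in\R^m$ describes the direction of $v$, and $v$ is proportional to $r>0$. Suppose that $\gamma(s)=\exp_x(sv)$ is defined and injective on $[0,1]$. Let $J$ be the Jacobi field with $J(0)=0$, $J'(0)=\xi$, and set
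\[
F(b,r,\theta)=[J(1)]\in\dot\gamma(1)^\perp/\R\dot\gamma(1).
\]
We call $(b_0,r_0,\theta_0)$ a \emph{refocusing} if $F$ vanishes there. It is \emph{degenerate} if
\[
F(b_0,r(\theta),\theta)=O(|\theta-\theta_0|^9)
\]
for some smooth function $r$ with $r(\theta_0)=r_0$. This does not depend on the coordinates. A conjugate pair $(z,s,\xi)$, $(z,s',\xi')$, scaled so that $\xi$ is unit, defines the refocusing $(\gamma_z(s),\xi^\sharp,(s'-s)\dot\gamma_z(s))$.

\begin{lemma}\label{lem_nondeg}
In the notation of section~\ref{sec_slice}, the following hold.

(a) If $(c_i,c_j)$ defines a nondegenerate refocusing, then $\p_\theta^\beta q^{ji}(0,p_i)\ne0$ for some $|\beta|\le8$.

(b) If this is so for $i=1$ and all $j\ne1$, then there are points $c\in\pi_M^{-1}(p_1)$, arbitrarily close to $c_1$, such that $c$ is the only preimage of $\pi_\M(c)$ over $K$.
\end{lemma}

\begin{proof}
Let $c(\theta)\in\pi_M^{-1}(p_i)$ be the point near $c_i$ with coordinate $\theta$. Let $c'(\theta)$ be the point near $c_j$ with the same $(\theta,y,\eta)$, and let $s'(\theta)$ be its parameter along the ray. By \eqref{qji}, their images $\zeta(\theta)$, $\zeta'(\theta)$ are covectors at the same point of $\M$ differing by $q^{ji}(\theta,p_i)\cdot\d\theta$. The class $[J_\zeta]$ is linear in $\zeta$, and $[J_{\zeta'(\theta)}]$ vanishes at $s'(\theta)$. If $q^{ji}(\theta,p_i)=O(|\theta|^9)$, then $[J_{\zeta(\theta)}](s'(\theta))=O(|\theta|^9)$. By \eqref{Jz}, the refocusing is then degenerate. This proves (a).

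For small $\theta$ and $i=1$, a second preimage of $\zeta(\theta)$ over $K$ must be near some $c_j$ with $j\ne1$, and then $q^{j1}(\theta,p_1)=0$. By (a) and \eqref{sub}, such $\theta$ form a set of measure zero near $0$.
\end{proof}

We need equations for degeneracy, valid for metrics and triples near a given metric and a given refocusing. Using the Gram--Schmidt process, we choose the parameters $(b,r,\theta)$ to depend smoothly on the metric, and only through its value at $x$. In the same way, for null vectors $w$ near $\dot\gamma(1)$ we choose $E_0(w),\dots,E_m(w)\in w^\perp$ forming a basis modulo $w$. We identify $F$ with its components $F_i=g(J(1),E_i(\dot\gamma(1)))$ and write $F=(F_0,F')$. At a refocusing, $\p_rF$ is a nonzero multiple of $[J'(1)]\ne0$, so we may assume that $\p_rF_0\ne0$. Solve $F_0=0$ for $r=r(b,\theta)$, and put
\[
G(b,\theta)=F'(b,r(b,\theta),\theta)\in\R^m .
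\]
A nearby triple is a degenerate refocusing exactly when
\begin{equation}\label{deg}
r=r(b,\theta),\qquad\p_\theta^\beta G(b,\theta)=0\quad\text{for }|\beta|\le8 .
\end{equation}
In particular, this is a closed condition on the metric and the triple together.

\subsection{Variations of the metric}
Fix $g$ and a timelike line field, spanned locally by a unit vector field $T$. For small $\phi\in C_0^\infty(M)$ define $g_\phi$ by
\[
g_\phi^{-1}=g^{-1}+2\phi\,T\otimes T .
\]
We write $\delta_\phi$ for the derivative at $\eps=0$ along $g_{\eps\phi}$.

\begin{lemma}\label{lem_var}
Let $(x,\xi,v)$ be a refocusing. Let $v(t)$ be a curve of null vectors orthogonal to $\xi$, with $v(0)=v$ and $v'(0)\notin\R v$. For every $j\ge0$ and $e\in\R^{m+1}$ there is $\phi$, vanishing near $x$ and $\gamma(1)$, such that
\[
\delta_\phi F(x,\xi,v(t))=t^je+O(t^{j+1}).
\]
\end{lemma}

\begin{proof}
We use only functions $\phi$ which vanish near the endpoints and whose derivatives of order at most $j+1$ vanish on $\gamma$. Then $D^{j+2}\phi$ is a symmetric $(j+2)$-form on the bundle $TM/\R\dot\gamma$ along $\gamma$. Since $\gamma$ is embedded, every such form with compact support in $(0,1)$ occurs.

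Let $\Psi_\eps^s$ be the geodesic flow of $g_{\eps\phi}$ on $T^*M$, and let $\rho_t=(x,v(t)^\flat)$. The Hamiltonian is perturbed by $\eps W$, where $W(y,\eta)=\phi(y)\eta(T)^2$. By Duhamel's formula,
\[
\p_\eps|_{\eps=0}\Psi_\eps^1=\d\Psi_0^1(H_w),\qquad w=\int_0^1W\circ\Psi_0^s\,\d s .
\]
Identify $T_{\rho_0}T^*M$ with the Jacobi fields along $\gamma$; the symplectic form becomes $\pm\omega$. Then $\p_t\rho_t|_{t=0}$ is the field $I$ with $I(0)=0$, $I'(0)=v'(0)$. The vertical vector $\xi^\flat$ is the field $J$, and we write $\p_J$ for the derivative in this vertical direction.

The components of $F$ are obtained by projecting $\p_J\Psi_\eps^1(\rho_t)$ to $TM$ and pairing with the $E_i$. The derivatives of $w$ of order at most $j+1$ vanish at $\rho_0$. In canonical coordinates we therefore have
\[
H_w(\rho_t)=O(t^{j+1}),\qquad\p_JH_w(\rho_t)=t^jY+O(t^{j+1}),
\]
where the Jacobi field $Y$ is determined by $\omega(Y,\cdot)=\pm D^{j+2}w(I,\dots,I,J,\cdot)/j!$. The terms of $\delta_\phi F$ in which $H_w$ is not differentiated, including the variation of the $E_i$, are $O(t^{j+1})$. Hence $\delta_\phi F_i=t^jg(Y(1),E_i)+O(t^{j+1})$. Let $K_i$ be the Jacobi field with $K_i(1)=0$, $K_i'(1)=E_i$. Then
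\begin{equation}\label{var}
g(Y(1),E_i)=-\omega(Y,K_i)=\pm\frac1{j!}\int_0^1g(\dot\gamma,T)^2\,D^{j+2}\phi(I,\dots,I,J,K_i)\,\d s .
\end{equation}

Suppose that the vectors \eqref{var} do not fill $\R^{m+1}$ as $\phi$ varies. Then the integral vanishes for all $\phi$ when $K_i$ is replaced by some nontrivial combination $K$ of the $K_i$. Since $g(\dot\gamma,T)\ne0$, the product $I(s)^jJ(s)K(s)$ vanishes in the symmetric algebra of $T_{\gamma(s)}M/\R\dot\gamma(s)$ for $0<s<1$. That algebra has no zero divisors, and $I(s),J(s)\notin\R\dot\gamma(s)$ for small $s>0$. So $K$ is tangent to $\gamma$ on an interval, and thus $K=(a_0+a_1s)\dot\gamma$. This contradicts $K'(1)\notin\R\dot\gamma(1)$.
\end{proof}

\begin{proposition}\label{pr_gen}
The metrics without degenerate refocusings form a residual set.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be a compact set of triples $(x,\xi,v)\in TM\oplus TM$ with $v\ne0$. Let $\mathcal O_{\mathcal K}$ be the open set of metrics for which all the corresponding geodesics are defined and injective on $[0,1]$. Let $\mathcal G_{\mathcal K}\subset\mathcal O_{\mathcal K}$ consist of those with no degenerate refocusing in $\mathcal K$. It is open by \eqref{deg} and compactness. We claim that it is dense in $\mathcal O_{\mathcal K}$.

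Take $g\in\mathcal O_{\mathcal K}$ and a degenerate refocusing $(b_0,r_0,\theta_0)$ of $g$ in $\mathcal K$. Consider the map
\[
\Xi(\phi,b,\theta)=\big(\p_{\theta_1}^jG(b,\theta)\big)_{j=0}^8\in\R^{9m},
\]
computed for $g_\phi$. Apply Lemma~\ref{lem_var} to the curve $\theta=\theta_0+(t,0,\dots,0)$, $r=r(b_0,\theta)$, with $e=(0,e')$. Along this curve,
\[
\delta_\phi G=\delta_\phi F'-\frac{\p_rF'}{\p_rF_0}\,\delta_\phi F_0=t^je'+O(t^{j+1}).
\]
Taking $j=0,\dots,8$, we get a finite dimensional space of functions $\phi$ on which $\p_\phi\Xi$ is surjective, its matrix being block triangular. It stays surjective at nearby triples.

The degenerate refocusings of $g$ in $\mathcal K$ form a compact set. Cover it by finitely many such neighborhoods, and let $\mathcal P$ be the sum of the corresponding spaces. If $\phi\in\mathcal P$ is small, each degenerate refocusing of $g_\phi$ in $\mathcal K$ is close to that compact set. It is then a regular zero of one of finitely many maps $\Xi$. Regular zeros form manifolds of dimension
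\[
\dim\mathcal P+(2n+1)+m-9m=\dim\mathcal P+17-6n<\dim\mathcal P .
\]
Their projections to $\mathcal P$ have measure zero, which proves the claim.

Now let $\mathcal K$ run over a countable collection containing arbitrarily small neighborhoods of every triple. For each $\mathcal K$, the union of $\mathcal G_{\mathcal K}$ and the complement of $\overline{\mathcal O_{\mathcal K}}$ is open and dense. Let $g$ lie in all these sets. Every refocusing of $g$ belongs to some $\mathcal K$ with $g\in\mathcal O_{\mathcal K}$, and then $g\in\mathcal G_{\mathcal K}$.
\end{proof}

\subsection{Recovery of spacelike singularities}

\begin{theorem}\label{thm_generic}
Let $n\ge3$. There is a residual set of Lorentzian metrics on $M$ for which the following hold, for every family of rays, every $\Omega$ as above, and every weight $\kappa$ without zeros.
\begin{itemize}
\item[(a)] Let $p\in T^*\Omega$ be spacelike and conormal to a ray $\gamma_{z_0}$. Then there is a filter $\chi$, supported in any prescribed neighborhood of $z_0$ and independent of $\kappa$, such that $L_\kappa^*\chi L_\kappa$ is a \PDO\ of order $-1$ on $\Omega$, essentially supported in the spacelike cone and elliptic at $p$.
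\item[(b)] All conjugate pairs are of finite type, and Theorem~\ref{thm_iff}(ii) holds with $\delta=1/33$ for every filter.
\item[(c)] The identity \eqref{WF} holds for all $f\in\mathcal E'(\Omega)$.
\end{itemize}
\end{theorem}

\begin{proof}
Take the residual set of Proposition~\ref{pr_gen}. For (a), let $c_1\in\pi_M^{-1}(p)$ be the point over $z_0$, and apply Lemma~\ref{lem_nondeg}(b) with $K=\overline\Omega$. We get $c\in\pi_M^{-1}(p)$ close to $c_1$ whose image $\zeta$ has no other preimage over $\overline\Omega$. Choose $\chi$ elliptic at $\zeta$, with $\sigma[\chi]\ge0$ and small essential support. At $\zeta$, the sum \eqref{split} has a single term, and Lemma~\ref{lem_N}(a) gives the claim.

By Lemmas~\ref{lem_nondeg}(a) and~\ref{lem_type}, every conjugate pair is of finite type. In the proof of Theorem~\ref{thm_iff} we can then use Lemma~\ref{lem_vdc} with $k=8$ in place of Proposition~\ref{pr_fin}. This gives (b), and (c) follows from Theorem~\ref{thm_WF}.
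\end{proof}

Adding finitely many filters from (a), we obtain ellipticity on any conically compact set of spacelike covectors conormal to the rays. We have not tried to optimize the exponent $1/33$.

\section{Cancellation of singularities}\label{sec_ex}

\subsection{The case $n=2$}
Here $[J]$ solves a scalar equation with simple zeros, so a conjugate pair persists under small perturbations of $g$. It is never of finite type, and for data near one ray it produces cancellation by \cite[Theorem~4.1]{LOSU}. The restriction $n\ge3$ in Theorem~\ref{thm_generic} is therefore necessary.

\subsection{The Schwarzschild metric}
Genericity cannot be dropped either, even for analytic vacuum metrics with $n=3$. Use the coordinates $(t,r,\vartheta)$, $\vartheta\in S^2$, in the Schwarzschild exterior. Along a null geodesic with angular momentum $a>0$, the point $\vartheta$ moves on a great circle with speed $a/r^2$. Let $\gamma_0$ be a segment on the photon sphere sweeping the angle $3\pi/2$. It passes over antipodal points $\pm\vartheta_1$ at the angles $\pi/4$ and $5\pi/4$. Let $u$ be a continuous odd function on $S^2$, supported near $\pm\vartheta_1$ and singular in all directions at $\vartheta_1$. Set $f=r^{-2}\beta(t,r)u(\vartheta)$, where $\beta$ is a cutoff equal to $1$ near $\gamma_0$. For every ray near $\gamma_0$, $L_1f$ is $1/a$ times the integral of $u$ over a great circle, hence zero. Yet $f$ has spacelike singularities conormal to $\gamma_0$.

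\subsection{Dependence on the weight}
On $\R\times S^n$, $n\ge3$, parameterize the rays by $t$. The map $\iota(t,x)=(t+\pi,-x)$ shifts each ray along itself. Take a small family of rays and $\Omega=\Omega_1\cup\iota\Omega_1$ with $\Omega_1$ small. Then $\Gamma=\Gamma'$ for every conjugate pair, and
\[
L_\kappa f=L_{\kappa_1}(f|_{\Omega_1})+L_{\kappa_2}(f\circ\iota|_{\Omega_1}),\qquad\kappa_1(z,s)=\kappa(z,s),\quad\kappa_2(z,s)=\kappa(z,s+\pi).
\]
For $\kappa=1$ the singularities cancel, as noted in \cite{LOSU}. In general, polarization of \eqref{symb} shows that $(L_{\kappa_j}^*\chi L_{\kappa_i})$ is a $2\times2$ \PDO\ on $\Omega_1$ whose principal symbol is the Gram matrix of $\kappa_1,\kappa_2$ for the measure $\sigma[\chi]\,\d\mu_p$. Take $\kappa_2/\kappa_1=\exp(w_1-w_2^2)$, where $w\in\R^{n-1}$ are stereographic coordinates of the direction of the ray. In these coordinates the fibers of $\pi_M$ are pieces of spheres or hyperplanes, so the ratio is constant on no open subset of a fiber. Thus the system is elliptic at $\pi_M(c)$ whenever $\sigma[\chi]\ge0$ is positive at $\pi_\M(c)$, and \eqref{WF} holds. On surfaces, this effect of the weight was found in \cite{MSU,HMS}. It shows that no condition on the metric alone is equivalent to \eqref{WF} for each fixed weight.

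\section{Applications}\label{sec_app}

\subsection{A time dependent potential}
Consider the operator $\Box_g+V$ in a domain with timelike boundary, as in \cite[Section~5.1]{LOSU}. By \cite{SY}, the Dirichlet-to-Neumann map determines the light ray transform of $V$ along the null geodesics that meet the boundary transversally at both ends. Let $n\ge3$, let $g$ be generic, and let $V$ be compactly supported in the interior. Applying $L^*\chi$ from Theorem~\ref{thm_generic}(a), followed by a parametrix, we recover $V$ microlocally, modulo a smoothing operator, at every spacelike covector conormal to such a geodesic. Conjugate points are allowed.

\subsection{Generic injectivity}
Injectivity of $L=L_1$ is known, under further geometric assumptions, for analytic metrics \cite{St,MST} and for stationary ones \cite{FIO}. Passing from analytic to generic metrics is an idea of \cite{SU05}. The stability estimate used there is not available here, and we use a category argument instead.

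Fix $a>0$. Let $\mathcal H$ be the open set of Lorentzian metrics on $\R^{1+n}$ for which $\p_t$ is timelike and all nonzero causal vectors $(v^0,v')$ satisfy $|v'|<a|v^0|$. Their maximal null geodesics are graphs over the $t$ axis, and we parameterize them by position and direction at $t=0$.

\begin{theorem}
Let $n\ge3$. For a residual set of $g\in\mathcal H$, the transform $L$ is injective on $\mathcal E'(\R^{1+n})$.
\end{theorem}

\begin{proof}
For integers $j,k\ge1$, let $\mathcal Z_{jk}$ be the set of $g\in\mathcal H$ for which $Lf=0$ has a solution supported in the closed ball of radius $j$, with $\|f\|_{-j}\le k$ and $\|f\|_{-j-1}=1$. It is closed by Rellich's theorem, because for every test function $u$, the function $L^*u$ depends continuously on $g$ in $C^\infty$ on that ball. It remains to show that the complement of $\mathcal Z_{jk}$ is dense.

Let $\Omega$ be the ball of radius $j+1$. The covector $\d x^1$ annihilates $\p_t$, so it is spacelike. Consider the refocusings with both endpoints in $\overline\Omega$ and $\xi$ parallel to $(\d x^1)^\sharp$. They stay in a compact set, locally uniformly in $g$, since all rays leave $\overline\Omega$ for good and short rays have no conjugate points. By \eqref{deg} and Proposition~\ref{pr_gen}, the metrics for which none of them is degenerate form an open dense set. By Whitney's approximation theorem, the analytic metrics in this set are dense as well.

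Let $g$ be one of those, and suppose that $0\ne f\in\mathcal E'(\Omega)$ and $Lf=0$. Let $x_0$ maximize $x^1$ on $\supp f$. Lemma~\ref{lem_nondeg}(b) gives $c$ over $(x_0,\d x^1)$ that is the only preimage of $\pi_\M(c)$ over $\overline\Omega$. As $\pi_\M$ is an immersion, this is the Bolker condition at $c$. By \cite[Theorem~1.3]{MST}, if an analytic ray transform satisfies the Bolker condition at $c$, the data vanish near the ray of $c$, and $f$ vanishes on one side of a hypersurface with conormal $\pi_M(c)$, then $f$ vanishes near the base point. This contradicts $x_0\in\supp f$. Hence $g\notin\mathcal Z_{jk}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ch} H.~Chihara, \emph{Microlocal analysis of double fibration transforms with conjugate points}, arXiv:2412.14520.
\bibitem{CNSW} M.~Christ, A.~Nagel, E.~M. Stein and S.~Wainger, \emph{Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. 150 (1999), 489--577.
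\bibitem{FIO} A.~Feizmohammadi, J.~Ilmavirta and L.~Oksanen, \emph{The light ray transform in stationary and static Lorentzian geometries}, J. Geom. Anal. 31 (2021), 3656--3682.
\bibitem{HMS} S.~Holman, F.~Monard and P.~Stefanov, \emph{The attenuated geodesic X-ray transform}, Inverse Problems 34 (2018), 064003.
\bibitem{HU} S.~Holman and G.~Uhlmann, \emph{On the microlocal analysis of the geodesic X-ray transform with conjugate points}, J. Differential Geom. 108 (2018), 459--494.
\bibitem{H} L.~H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer, 1985.
\bibitem{JR} S.~R. Jathar and J.~Railo, \emph{Double fibration transforms: geometry and microlocal analysis}, arXiv:2611.01760.
\bibitem{KT} W.~Klingenberg and F.~Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.
\bibitem{LOSU} M.~Lassas, L.~Oksanen, P.~Stefanov and G.~Uhlmann, \emph{The light ray transform on Lorentzian manifolds}, Comm. Math. Phys. 377 (2020), 1349--1379; arXiv:1907.02210.
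\bibitem{MST} M.~Mazzucchelli, M.~Salo and L.~Tzou, \emph{A general support theorem for analytic double fibration transforms}, arXiv:2306.05906.
\bibitem{MSU} F.~Monard, P.~Stefanov and G.~Uhlmann, \emph{The geodesic ray transform on Riemannian surfaces with conjugate points}, Comm. Math. Phys. 337 (2015), 1491--1513.
\bibitem{St} P.~Stefanov, \emph{Support theorems for the light ray transform on analytic Lorentzian manifolds}, Proc. Amer. Math. Soc. 145 (2017), 1259--1274.
\bibitem{SU05} P.~Stefanov and G.~Uhlmann, \emph{Boundary rigidity and stability for generic simple metrics}, J. Amer. Math. Soc. 18 (2005), 975--1003.
\bibitem{SU12} P.~Stefanov and G.~Uhlmann, \emph{The geodesic X-ray transform with fold caustics}, Anal. PDE 5 (2012), 219--260.
\bibitem{SY} P.~Stefanov and Y.~Yang, \emph{The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds}, Anal. PDE 11 (2018), 1381--1414.
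\bibitem{Su} H.~J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973), 171--188.
\bibitem{Wang} Y.~Wang, \emph{Microlocal analysis of the light ray transform on globally hyperbolic Lorentzian manifolds}, arXiv:2104.08576.
\end{thebibliography}

\end{document}
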